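# The subdivided $K_4$ is not Ramsey size-linear, and $(P_2\cup P_3)$-free graphs have no quadratic $\chi$-bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K_4^*$ be $K_4$ with one edge subdivided once. We prove that $R(K_4^*,K_k)\ge k^{2+\varepsilon}$ for an absolute constant $\varepsilon>0$ and all large $k$. Consequently, graphs with no induced $P_2\cup P_3$ have no quadratic $\chi$-binding function. The theorem also answers two 1993 questions of Erdős, Faudree, Rousseau and Schelp in the negative, and gives an explicit minimally non-Ramsey size-linear graph other than $K_4$.

## 1. Introduction

The complement of $P_2\cup P_3$ is $K_4^*$. This links two problems.

**Colouring.** Wagon [13] proved that graphs with no induced $2P_2$ satisfy $\chi\le\binom{\omega+1}{2}$. For graphs with no induced $P_2\cup P_3$, Bharathi and Choudum [3] proved $\chi\le\binom{\omega+2}{3}$. Chen [5] improved this to $O(\omega^3\ln\ln\omega/\ln\omega)$, leaving open whether a quadratic bound holds. The best previous lower bound known to us is $\Omega(\omega^2/\ln\omega)$, from complements of triangle-free Ramsey graphs [10].

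**Ramsey size-linearity.** A graph $F$ is *Ramsey size-linear* if $R(F,J)=O(e(J))$ for all graphs $J$ without isolated vertices. Erdős, Faudree, Rousseau and Schelp [6] showed that this forces every subgraph of $F$ on $p\ge2$ vertices to have at most $2p-3$ edges. They asked whether this condition is sufficient, and specifically whether $K_4^*$ is Ramsey size-linear. The latter question was repeated in [2].

Bradač, Gishboliner and Sudakov [4] proved that every subdivision of $K_4$ on at least six vertices is Ramsey size-linear, and that $R(K_4^*,J)=O(e(J))$ for bipartite $J$. Their counting argument also gives $R(K_4^*,K_k)=O(k^{5/2})$. The best previous lower bound known to us is $R(K_4^*,K_k)\ge R(K_3,K_k)\ge(\frac12+o(1))k^2/\ln k$, from [8].

**Theorem 1.** *There is $\varepsilon>0$ such that $R(K_4^*,K_k)\ge k^{2+\varepsilon}$ for all large $k$.*

**Corollary 2.** *There is $\varepsilon>0$ such that, for all large $k$, some graph with no induced $P_2\cup P_3$ has $\omega\le k$ and $\chi\ge k^{2+\varepsilon}$.*

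*Proof.* Let $H$ contain no $K_4^*$ and have $\alpha(H)<k$. Then $\overline H$ has no induced $P_2\cup P_3$, and $\chi(\overline H)\ge |V(H)|/4$ because $H$ has no $K_5$. Apply Theorem 1 and decrease $\varepsilon$. ∎

**Corollary 3.** *The graph $K_4^*$ is 2-degenerate and satisfies the $2p-3$ condition, but is not Ramsey size-linear. All its proper subgraphs are Ramsey size-linear.*

*Proof.* The first assertion follows by inspection and Theorem 1. For the second, connected graphs with $e\le v+1$ are Ramsey size-linear [6], and this applies to $K_4^*$ minus any edge. ∎

Wigderson [14] proved non-constructively that there are infinitely many minimally non-Ramsey size-linear graphs, and asked for an example other than $K_4$. Corollary 3 supplies one.

### Outline

A *diamond* consists of an edge, its *spine*, and two distinct common neighbours of its ends, its *tips*. It need not be induced. A graph contains $K_4^*$ exactly when the tips of some diamond have a third common neighbour.

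An $N$-vertex graph with independence number far below $\sqrt N$ has average degree far above $\sqrt N$. Its neighbourhoods must therefore contain many edges, so we must create many diamonds while controlling their tips.

We lay out copies of a small random gadget in two colours, over two independent partitions of the vertex set. This overlay adapts the construction of Hefty, Horn, King and Pfender [8]. Each colour destroys the large independent sets of the other, except for sets in which most pairs have a common neighbour. The gadget handles these exceptions. Its neighbourhoods have small independence ratio, and the Erdős–Ko–Rado theorem reduces every exceptional set to sets that behave like neighbourhoods.

We use two standard results.

**Erdős–Ko–Rado, with uniqueness** (see [9]). If $n>2g$, an intersecting family of $g$-subsets of an $n$-set contains at most a fraction $g/n$ of all $g$-subsets. Equality holds only for a *star*, the family of all $g$-sets through one point.

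**The Kleitman–Winston lemma** (see [12, Lemma 1]). Suppose that in a graph on $v$ vertices every set $Y$ with $|Y|\ge R$ spans at least $\sigma\binom{|Y|}{2}$ edges, where $0\le\sigma\le1$. If $R\ge e^{-\sigma j_0}v$ and $j\ge j_0$, there are at most $\binom v{j_0}\binom R{j-j_0}$ independent $j$-sets.

Counting independent sets and then sampling follows [1, 11]. The matrix graph in Section 2.3 was suggested by the low-rank matrix complexes of [7].

## 2. The gadget

Put $\zeta=10^{-3}$ and $\eta=10^{-7}$, and fix a prime $q>2^{100/\eta}$. Let $r\to\infty$ through multiples of $301$, and put
$$Q=q^r,\qquad \lambda=Q^{\eta/2}.$$
Then $2^r\le\lambda^{1/50}$. Constants may depend on $q$ but not on $r$, and $r$ is always assumed large.

### 2.1 Lines and words

Let $\mathbb A=\mathbb F_q^{301}$ and $n=q^{301}$. Fix a quadratic form $\psi$ on $\mathbb F_q^2$ that vanishes only at $0$. A *line* will mean an affine line in $\mathbb A$ with one of the $q^{200}$ directions
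$$(1,x_1,\psi(x_1),\dots,x_{100},\psi(x_{100})),\qquad x_i\in\mathbb F_q^2.$$
No three of these vectors are linearly dependent. Otherwise they would lie on an affine line. Along it, each equation $z_i=\psi(x_i)$ would be a quadratic with three roots. Then $\psi$ would vanish on the differences of the $x_i$, and the vectors would coincide.

It follows that three pairwise collinear points lie on one line. Let $B(u)$ be the union of the lines through a point $u$. Its size is
$$g=1+(q-1)q^{200}\ge q^{201}/2.$$
For distinct collinear points $u,v$, the set $B(u)\cap B(v)$ is the line through them.

A *word* is an element $u$ of $\mathbb A^r$, and we put $B(u)=\prod_iB(u_i)$. A *flat* is a product of $r$ lines, so it has $Q$ words. We record two immediate facts.

**(W1)** If $u_i,v_i$ are distinct and collinear for all but at most $j$ coordinates, then $|B(u)\cap B(v)|\le Qn^j$.

**(W2)** In a product set, consider coordinates that each take at least $q$ values. The proportion of words agreeing with a given word in more than $\xi r$ of these coordinates is at most $2^rQ^{-\xi}$.

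### 2.2 A code

Put $d=8r/301$, so that $n^d=Q^8$. A Hamming ball of radius $d$ has at most $2^rQ^8$ words. We can therefore greedily choose a code $\Phi\subseteq\mathbb A^r$ with all pairwise distances greater than $d$ and with size
$$f=\lceil\lambda Q^{-10}n^r\rceil.$$
Put $\pi=f/n^r=(1+o(1))\lambda Q^{-10}$.

A *twist* is a uniformly random element $\gamma$ of $\operatorname{Sym}(\mathbb A)^r$, acting coordinatewise. Each word lies in $\gamma\Phi$ with probability $\pi$.

Given a word $w$, at most one codeword is within distance $d/2$ of $w$. Call it *exceptional*. If $w\in\Phi$, it is $w$ itself.

**Lemma 4.** *Conditional on $\gamma w=u$, any given word $v$ is the image of a non-exceptional codeword with probability at most $Q^{-3}$.*

*Proof.* Let $u,v$ differ on a set $S$ of $j$ coordinates. We may assume $j>d/2$. Only codewords differing from $w$ exactly on $S$ can map to $v$, and each does so with probability $(n-1)^{-j}$. By the distance condition, there are at most $\max(1,n^{j-d})$ of them. The probability is thus at most $2^rn^{-d/2}\le Q^{-3}$. ∎

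### 2.3 The base graph

Let $\Gamma$ be the graph on the $4\times4$ matrices over $\mathbb F_Q$ in which two matrices are adjacent if their difference has rank two. It has $m=Q^{16}$ vertices and is regular of degree $\delta=\Theta(Q^{12})$. Let $n_1=\Theta(Q^7)$ be the number of rank-one matrices.

Two vertices are *far* if their difference is invertible. A *midpoint* of an edge $bc$ is a matrix $z$ such that $b-z$ and $c-z$ have rank one. A triangle $abc$ is *generic with centre $z$* if $a-z,b-z,c-z$ have rank one, their column spaces are linearly independent, and their row spaces are linearly independent.

**Lemma 5.**

(a) *Two far vertices have $O(Q^8)$ common neighbours.*

(b) *Every edge $bc$ has $\kappa=Q(Q+1)$ midpoints. For each midpoint $z$, all but $O(Q^5)$ of the matrices $a$ with $\operatorname{rk}(a-z)=1$ form a generic triangle $abc$ with centre $z$.*

(c) *Every edge lies in $O(Q^9)$ triangles, of which $O(Q^8)$ are not generic. The centre of a generic triangle is unique.*

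(d) *If $abc$ is generic, all but $O(Q^8)$ common neighbours of $b,c$ are far from $a$.*

*Proof.* We may translate, and multiply on either side by invertible matrices.

(a) The common neighbours of $0$ and $I$ are the rank-two idempotents. Each is determined by its image and kernel.

For the remaining parts, take $b=0$ and $c=\operatorname{diag}(1,1,0,0)$.

(b) The row and column spaces of a midpoint lie in those of $c$. So the midpoints are the rank-one idempotents of the upper-left $2\times2$ block, and there are $Q(Q+1)$ of these. The triangle is generic unless the row or column space of $a-z$ lies in that of $c$. This excludes $O(Q^5)$ matrices.

(c) Write a common neighbour in $2\times2$ blocks as
$$X=\begin{pmatrix}A&U\\W&E\end{pmatrix}.$$
Suppose that $E$ has a nonzero entry. Let $R$ be the rank-one matrix agreeing with $X$ on the row and column of that entry. Pivoting shows that $X-R$ and $X-c-R$ have rank one. So the triangle is generic with centre $X-R$. Conversely, for any centre $z$, the matrix $X-z$ has nonzero lower-right block and agrees with $X$ outside the upper-left block. It therefore equals $R$. There are at most $\kappa n_1=O(Q^9)$ such $X$.

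Now suppose $E=0$. At most $2Q^8$ matrices have $U=0$ or $W=0$. Otherwise $U,W$ have rank one, and both $A$ and $A-I$ map $\ker W$ into $\operatorname{im}U$. Hence $\ker W=\operatorname{im}U$, and $A$ preserves this one-dimensional space. There are $O(Q^3)$ choices for $U$, then $O(Q^2)$ for $W$, and $Q^3$ for $A$.

(d) Write $a=z+R$, and consider a generic common neighbour $z'+R'$. Apart from an $O(1/Q)$ proportion of choices, the following hold:

- the $2\times2$ idempotents $z,z'$ have different images and different kernels;
- the column spaces of $R,R'$ are independent modulo that of $c$, and likewise for rows.

The first condition makes $z-z'$ invertible on the upper-left block. The second then shows that $(z-z')+R-R'$ has rank four. ∎

### 2.4 Definition of the gadget

Choose independent twists $\gamma_a$ for $a\in V(\Gamma)$. A vertex $x=(a,\phi)$ of $V(\Gamma)\times\Phi$ has *base* $a$, *label* $\phi$ and *word* $\bar x=\gamma_a\phi$.

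Join $x,y$ in a graph $G_0$ if their bases are adjacent, $\bar y\in B(\bar x)$, and their words agree in at most $\eta r$ coordinates.

Call a diamond of $G_0$ *bad* if the bases of its tips are not far, or its tips have a third common neighbour in $G_0$. The *gadget* $G$ is obtained by deleting the spines of all bad diamonds.

**Lemma 6.** *Let $abc$ be a generic triangle, let $x,x'$ have bases $b,c$, and let $w$ be a word. Condition on any values of $\gamma_aw,\bar x,\bar x'$ for which $xx'\in E(G_0)$. Then $xx'$ is deleted with probability at most $Q^{-\zeta/2}$.*

*Proof.* The twists remain independent. Let $J$ be the set of coordinates where $\bar x,\bar x'$ agree, and put $Y=B(\bar x)\cap B(\bar x')$. By (W1), $|Y|\le Q^{1+301\eta}$. Outside $J$, the factors of $Y$ are lines.

A *candidate* is a vertex whose base is a common neighbour of $b,c$ and whose word lies in $Y$. Every common neighbour of $x,x'$ is a candidate. Put $\Lambda=Q^{\zeta/10}$. The expected number of candidates with base other than $a$ is
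$$O(Q^9|Y|\pi)=O(\lambda Q^{301\eta})\le\Lambda.$$
By Lemma 4, the expected number with base $a$ is at most two. Consider four events.

1. A candidate has a base $a'\ne a$ such that $a'bc$ is not generic or $a'$ is not far from $a$. By Lemma 5, this has probability $O(\Lambda/Q)$.

2. Two candidates have distinct bases other than $a$, both forming generic triangles with $bc$, that are not far. By Lemma 5(d), this has probability $O(\Lambda^2/Q)$.

3. Two candidates have the same base. By Lemma 4, this has probability at most $(1+\Lambda)|Y|Q^{-3}$. For base $a$, we use that one of the two labels is non-exceptional.

4. Two candidates with distinct bases have words agreeing in more than $\zeta r$ coordinates outside $J$. One of the bases differs from $a$, so (W2) bounds the probability by $(\Lambda+2)\Lambda\,2^rQ^{-\zeta}$.

If none occurs, the candidates have pairwise far bases. It remains to bound the chance of a third common neighbour.

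Fix two vertices $y,y'$ with far bases. Condition on values of their words that make them candidates and agree in at most $\zeta r$ coordinates outside $J$. By (W1),
$$|B(\bar y)\cap B(\bar y')|\le Qn^{(\eta+\zeta)r}\le Q^{1.31}.$$
A common neighbour of $y,y'$ has one of $O(Q^8)$ bases, all different from the bases of $y,y'$. Unless event 1 occurs, its base is not $a$. Using Lemma 4 for the bases $b,c$, the expected number of common neighbours other than $x,x'$ with base different from $a$ is at most
$$O(Q^8Q^{1.31}\pi)+2Q^{1.31}Q^{-3}\le Q^{-0.6}.$$
Summing over $y,y'$ and their words contributes at most $(\Lambda+2)^2Q^{-0.6}$.

The total probability is $O(2^rQ^{-0.8\zeta})\le Q^{-\zeta/2}$. ∎

Put
$$\rho=(g/n)^r,\qquad D=\delta\rho f=\delta\pi g^r.$$
The gadget has the following properties.

**(G1)** It contains no $K_4^*$. The tips of each diamond have distinct nonadjacent bases. In particular, an edge is the spine of at most $\binom m2$ diamonds.

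**(G2)** Any two vertices with adjacent bases are adjacent with probability at least $\rho/2$.

**(G3)** $D\le mf$ and $D^2\ge m^7f$.

Property (G1) holds by construction. For (G2), the two words are independent and uniform, so $\bar y\in B(\bar x)$ with probability $\rho$. Now apply (W2), and then Lemma 6 with any generic triangle on the base edge. For (G3), the first inequality is clear, and
$$D^2/f=\delta^2\pi(g^2/n)^r=\Omega\!\left(Q^{24-10+101}4^{-r}\right)\ge Q^{112}=m^7.$$

### 2.5 Independent sets in neighbourhoods

A *box* is a product of $r$ subsets of $\mathbb A$, each of size $g$. If the base of $x$ is adjacent to $a$, define the box
$$F_a(x)=\gamma_a^{-1}B(\bar x).$$
It is uniformly distributed over all boxes. It contains the label of every neighbour of $x$ with base $a$.

We need a version of the independence number that tolerates later edge deletions. For $X\subseteq V(G)$, let
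$$\alpha^*(X)=\min\{\alpha(G')+e(G')/m:\ G'\text{ a spanning subgraph of }G[X]\}.$$
This function is monotone, subadditive and at most $|X|$. If edges of a fixed $G$ are deleted at random, each with probability at most $1/m$ and not necessarily independently, then the expected independence number on $X$ is at most $\alpha^*(X)$.

**Lemma 7.** *For a base vertex $a$ and any word $w$, let $X_{a,w}$ be the set of vertices $x$ with base adjacent to $a$ and $w\in F_a(x)$. Then $\mathbb E\,\alpha^*(X_{a,w})\le D\lambda^{-0.4}$.*

*Proof.* Condition on $\gamma_aw=u$. The condition $w\in F_a(x)$ becomes $\bar x\in B(u)$. The set $B(u)$ is a union of $q^{200r}\le2^rg^r/Q$ flats.

Fix one such flat $S$. Let $X_S$ be the set of vertices with base in $N_\Gamma(a)$ and word in $S$, and put $h=\delta Q\pi=\Theta(\lambda Q^3)$. It suffices to prove
$$\mathbb E\,\alpha^*(X_S)=O(h/\sqrt\lambda),\tag{1}$$
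since summing over the flats then gives $O(2^rD/\sqrt\lambda)$.

Define a deterministic graph $\Sigma$ on $N_\Gamma(a)\times S$. Join $(b,v)$ and $(c,v')$ if $abc$ is generic and $v,v'$ agree in at most $\eta r$ coordinates.

We first show that $\Sigma$ is locally dense. Let $Y\subseteq V(\Sigma)$ have size at least $R=\lceil\delta Q/\lambda\rceil$. For each of the $n_1$ matrices $z$ with $\operatorname{rk}(a-z)=1$, let $Y_z$ consist of the $(b,v)\in Y$ for which $z$ is a midpoint of $ab$. Then $\sum_z|Y_z|=\kappa|Y|$, so
$$\sum_z|Y_z|^2\ge\kappa^2|Y|^2/n_1.\tag{2}$$
By Lemma 5(b) and (W2), the pairs in $Y_z^2$ that are not edges of $\Sigma$ with centre $z$ contribute in total at most
$$\kappa|Y|\,n_1Q\,\bigl(O(Q^{-2})+2^rQ^{-\eta}\bigr).$$
Since $\delta=\Theta(n_1^2/\kappa)$, this is an $O(\lambda2^rQ^{-\eta})=o(1)$ fraction of the right side of (2). Centres are unique, so
$$2e(\Sigma[Y])\ge\sigma|Y|^2,\qquad \sigma=\frac{\kappa^2}{2n_1}=\Theta(Q^{-3}).$$

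Identify $X_S$ with a random subset of $V(\Sigma)$ by recording bases and words. Any $j$ elements with distinct bases are all present with probability $\pi^j$. Take
$$j_0=\lceil\sigma^{-1}\ln\lambda\rceil,\qquad j=\lceil h/\sqrt\lambda\rceil,$$
so that $j_0\ln h=O(Q^3r^2)=o(j)$. By the Kleitman–Winston lemma, the expected number of independent $j$-sets of $\Sigma[X_S]$ with distinct bases is at most
$$(\delta Q)^{j_0}\binom R{j-j_0}\pi^j\le h^{j_0}\left(\frac{11}{\sqrt\lambda}\right)^{j-j_0}\le e^{-j}.$$
By Lemma 4, the expected number of vertices of $X_S$ sharing a base with another is at most $hQ^{-2}$. Therefore
$$\mathbb E\,\alpha(\Sigma[X_S])\le j+\delta e^{-j}+hQ^{-2}=O(h/\sqrt\lambda).$$

Every edge of $\Sigma[X_S]$ belongs to $G_0$. By Lemma 5(c), their expected number is $O(\lambda h)$. By Lemma 6, the expected number missing from $G$ is $O(\lambda hQ^{-\zeta/2})$. Deleting an edge raises the independence number by at most one. Taking $G'=\Sigma[X_S]\cap G$ proves (1). ∎

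A *pattern* is an $r$-tuple $\mathcal P=(\mathcal P_1,\dots,\mathcal P_r)$ of maximal intersecting families of $g$-subsets of $\mathbb A$. A box *belongs to* $\mathcal P$ if its $i$th factor lies in $\mathcal P_i$ for every $i$. There are $A_0^r$ patterns, for a constant $A_0$. Let $X_{a,\mathcal P}$ be the set of vertices $x$ with base adjacent to $a$ whose box $F_a(x)$ belongs to $\mathcal P$.

**Lemma 8.** *There are constants $\varepsilon_0>0$ and $0<\nu<1$ such that $L=e^{\varepsilon_0r}$ is at most $m$ and the following hold.*

(a) *$\mathbb E\,\alpha^*(X_{a,\mathcal P})\le D/L$ for all $a$ and $\mathcal P$.*

(b) *If at most $\nu\ell^2$ ordered pairs in a list of $\ell$ boxes are disjoint, then at least $\ell/(2L^{1/4})$ of the boxes belong to one pattern.*

*Proof.* (a) By the Erdős–Ko–Rado theorem, there is a constant $c_0>0$ such that each $\mathcal P_i$ is a star or has density at most $(1-c_0)g/n$. Put $\varepsilon_1=\eta/3010$, so that $n^{\varepsilon_1r}=\lambda^{0.2}$.

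If more than $\varepsilon_1r$ coordinates are not stars, then
$$\mathbb E|X_{a,\mathcal P}|\le D(1-c_0)^{\varepsilon_1r}.$$
Otherwise, consider the words $w$ whose entry in each star coordinate is the common point of that star. There are at most $\lambda^{0.2}$ of them, and every box in $\mathcal P$ contains one. Lemma 7 gives $\mathbb E\,\alpha^*(X_{a,\mathcal P})\le D\lambda^{-0.2}$. A sufficiently small $\varepsilon_0$ covers both cases.

(b) Choose a constant integer $s\ge2$ with $A_0^{r/s}\le L^{1/4}$, and put $\nu=s^{-2}$. Sample $s$ boxes independently from the list. With probability at least $1/2$ they pairwise intersect, and hence belong to a common pattern. If $\mu$ is the largest proportion of the list in one pattern, then $1/2\le A_0^r\mu^s$. Thus $\mu\ge1/(2L^{1/4})$. ∎

## 3. The construction

Each of $L,m,f$ is $e^{\Theta(r)}$. Set
$$M=(mf)^{20},\qquad N=Mf,\qquad t=\left\lceil\frac{N^{1/2}L^{1/4}}D\right\rceil,\qquad T=\frac{tM}m,$$
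$$k=\lceil N^{1/2}L^{-1/8}\rceil,\qquad k_0=\frac{k}{\ln^3N}.$$
Then $t\ge M^{0.45}$ and $M^{0.49}\le k\le M^{0.525}$. By (G3),
$$\beta:=\frac{(2tm)^2}{M}\le\frac{16m^2L^{1/2}f}{D^2}\le m^{-4}.\tag{3}$$
We construct an $N$-vertex graph $H$ with no $K_4^*$ and with $\alpha(H)<k$.

**Cells.** The vertex set $V$ is a union of disjoint *layers* $V_\phi$, for $\phi\in\Phi$, each of size $M$. There are two colours $j\in\{1,2\}$, and we write $j'=3-j$. For each colour and layer, independently choose a uniform bijection from the layer to $[M]$. The vertices receiving the same number in colour $j$ form a *$j$-cell*. Each cell has one vertex in each layer.

**Blocks.** For each colour $j$, choose a sequence of $T$ independent *blocks*. A block consists of a uniform injection from $V(\Gamma)$ to the $j$-cells, called its *placement*, and an independent copy of $G$. Draw this copy on $V$ by sending $(a,\phi)$ to the vertex of $V_\phi$ in the cell assigned to $a$.

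The *ball* $U_C$ of a $j$-cell $C$ is the union of $C$ and all cells that share a block of colour $j$ with $C$. Two vertices or cells are *$j$-close* if they lie in a common ball of colour $j$.

A block is *accepted* if no two of its cells are close with respect to the earlier blocks of its colour, whether accepted or not. Let $H_j$ be the union of the gadgets in the accepted blocks of colour $j$.

Two accepted blocks of one colour share at most one cell. Moreover, if three distinct cells pairwise share accepted blocks, these blocks coincide. Otherwise they would be three distinct blocks, and the last would have been rejected.

Hence every triangle, and so every diamond, of $H_j$ lies in one gadget. The tips of a diamond lie in distinct cells, so any common neighbour of the tips lies in the same gadget. By (G1), $H_j$ contains no $K_4^*$.

**Combining the colours.** A pair $\{y,z\}$ is *$j$-blocked* if one of the following holds, possibly after exchanging $y$ and $z$:

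- $yz\in E(H_j)$;
- some $x$ satisfies $xy,xz\in E(H_j)$;
- for some $x$, the vertices $x,y$ are the tips of a diamond of $H_j$, and $xz\in E(H_j)$.

A $j$-blocked pair is $j$-close. In the first case it lies in the ball of every cell of its block. In the other cases it lies in the ball of the cell of $x$.

A gadget edge of colour $j$ *survives* if its block is accepted, it is not $j'$-blocked, and it is not the spine of a diamond of its gadget whose tips are $j'$-close. Let $H$ consist of the surviving edges.

**Lemma 9.** *$H$ contains no $K_4^*$.*

*Proof.* An edge of both $H_1$ and $H_2$ does not survive, so each edge of $H$ has one colour. Every triangle is monochromatic, since two edges of one colour block a third edge of the other.

Thus every diamond is monochromatic, say of colour $j$. Suppose that its tips $x,y$ have a third common neighbour $z$. The edges $xz,yz$ cannot both have colour $j$, because $H_j$ has no $K_4^*$. If exactly one has colour $j$, the other is $j$-blocked. If both have colour $j'$, the tips are $j'$-close and the spine does not survive. ∎

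## 4. The independence number

Below, "with high probability" means with probability tending to one as $r\to\infty$. Pairs from a set are counted as ordered pairs, including equal entries. A set is *$j$-transversal* if it meets each $j$-cell at most once.

### 4.1 Cells and balls

**Lemma 10.** *There is a constant $\theta>0$ such that the following hold with high probability.*

(a) *Every cell lies in at most $2t$ blocks.*

(b) *Every $k$-set contains a $j$-transversal subset of size at least $k/10$, for some $j$.*

(c) *The balls of two distinct cells, of either colour, share at most $M^{1/10}$ vertices. A ball shares at most $\ln^2N$ vertices with each cell of the other colour.*

(d) *For every nonempty $I\subseteq V$, at most $\nu|I|^2/2$ pairs from $I$ lie in a common light ball. Here a ball is light if it contains at most $\theta|I|$ vertices of $I$.*

*Proof.* (a) The number of blocks through a cell is binomial with mean $t\ge M^{0.45}$. Apply Chernoff's inequality. When (a) holds, each ball has at most $2tm$ cells.

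(b) Choose $\lfloor k/10\rfloor$ cell numbers in each colour, and a $k$-set in the chosen $1$-cells. It lies in the chosen $2$-cells with probability at most $(k/M)^k$. So the failure probability is at most
$$M^{k/5}f^k(k/M)^k\le M^{-0.2k}.$$

(c) A hypergeometric variable, or a sum of independent indicators, with mean at most one exceeds $\ln^2N$ with probability smaller than every fixed power of $1/N$. We use this with a union bound.

Let $C,C'$ be distinct cells of one colour. The number of blocks containing both has mean at most $tm/M\le1$. Expose the blocks through $C$, and suppose there are at most $2t$. Among the other blocks, the number containing $C'$ and a further cell of $U_C$ is binomial with mean
$$O(T\cdot tm\cdot m^2/M^2)=O(\beta).$$
So $|U_C\cap U_{C'}|\le f(1+2m\ln^2N)\le M^{1/10}$ with the required probability.

For different colours, expose the placements as maps into $[M]$ before choosing the bijections on the layers. In each layer, the intersection of two balls is hypergeometric with mean at most $\beta$. This gives the bound $f\ln^2N$. The intersection of a ball with a cell of the other colour is a sum of $f$ independent indicators, with mean at most $2tmf/M\le1$.

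(d) Fix a constant integer $s\ge2$ such that $M^{2s}\beta^{s^2}=o(1)$. This is possible by (3), since $M=m^{O(1)}$. Choose $\theta$ with $2s^3\theta<(\nu/4)^{s^2}$.

Suppose (d) fails for $I$. Then light balls of one colour cover more than $\nu|I|^2/4$ pairs. Assign one such ball to each covered pair. Sample $x_1,\dots,x_s,y_1,\dots,y_s$ independently from $I$. By Jensen's inequality, applied twice, all pairs $(x_i,y_l)$ are covered with probability at least $(\nu/4)^{s^2}$. The probability that an assigned ball contains one of the other samples is at most $2s^3\theta$.

Hence there are samples and cells $C_{il}$ such that $U_{C_{il}}$ contains $x_i,y_l$ and no other sample. The samples lie in distinct cells, and the $C_{il}$ are distinct.

Call $(i,l)$ *direct* if some block contains $x_i,y_l$ and no other sample. If $(i,l)$ is not direct, then $C_{il}$ contains no sample. It is joined to each of $x_i,y_l$ by a block containing exactly one sample. One such block may serve several cells $C_{il}$.

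We count these configurations, which no longer involve $I$. There are at most $M^{2s}$ choices of sample cells. There are $O(1)$ choices of which pairs are direct and which joining blocks coincide. A block required to contain $p+1$ specified cells, with $p\ge1$, contributes a factor at most
$$T(m/M)^{p+1}\le(tm/M)^p$$
to the expected count. Thus each direct pair contributes at most $tm/M\le\beta$. Each other pair, including the choice of $C_{il}$, contributes at most $M(tm/M)^2\le\beta$. The expected number of configurations is $O(M^{2s}\beta^{s^2})=o(1)$. ∎

### 4.2 Two sources of edges

Fix a colour $j$. Reveal the cells and all blocks of colour $j'$, and then reveal the blocks of colour $j$ in order. Whether a gadget edge of colour $j$ survives is determined when its block is revealed.

Call a step *regular* if no cell lies in more than $2t$ previously revealed blocks. At such a step, each vertex is close, in a given colour and with respect to those blocks, to at most $\beta M$ vertices of each layer. This implies the following.

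**(∗)** At a regular step, condition on the new gadget and on the cells assigned to at most two base vertices. Take two gadget vertices with distinct bases, at least one of which is still unassigned. The probability that their images are already close in a given colour is at most $2\beta$.

Indeed, after all other base vertices are placed, the remaining image is uniform among $M-m+1\ge M/2$ vertices of its layer.

**Lemma 11.** *With high probability, the following holds for both $j$. If $I$ is $j$-transversal, $k_0\le|I|\le k$, and at least $\nu|I|^2/2$ pairs from $I$ are neither $j$-close nor $j'$-blocked, then $I$ contains an edge of $H$.*

*Proof.* Fix $j$ and $I$. Once the cells are revealed, we may assume that $I$ is $j$-transversal. Call a pair *open* at a step if it is not $j'$-blocked and not yet $j$-close. Call the step *active* if it is regular and $I$ has at least $\nu|I|^2/2$ open pairs.

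At an active step, fix an open pair $(u,v)$ and an ordered edge $(a,b)$ of $\Gamma$. By (G2), with probability at least $\rho/(2M^2)$ the new block places $a,b$ at the cells of $u,v$ and its gadget contains $uv$.

Given this, (∗) and (G1) show that the block is rejected, or $uv$ is the spine of a diamond with $j'$-close tips, with probability at most $2\beta m^2$. Another cell of the block meets $I$ with probability at most $2mk/M$. Both bounds are $o(1)$. So, with conditional probability at least $1/2$, the edge survives and the block meets $I$ only in $u,v$.

Each such outcome is counted twice as $(u,v)$ and $(a,b)$ vary. An active step therefore creates an edge of $H[I]$ with probability at least
$$\frac{\nu|I|^2m\delta\rho}{16M^2}.$$
The probability that all $T$ steps are active and none does so is at most
$$\exp\!\left(-\frac{\nu|I|^2tD}{16N}\right)\le N^{-2|I|},$$
because $k_0tD/N\ge L^{1/8}/\ln^3N$ and $L$ is a positive power of $N$ up to constants in the exponent.

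Take a union bound over $I$. If Lemma 10(a) and the hypothesis on $I$ hold, all steps are active, since closeness only increases. ∎

For a cell $C$, define a set $N_C\subseteq U_C$ as follows. For each accepted block through $C$, let $a$ be the base vertex placed at $C$, and include all vertices of that block whose base is adjacent to $a$. Each $x\in N_C$ comes from a unique such block. Write $F_C(x)$ for its box $F_a(x)$ in that block.

**Lemma 12.** *With high probability, the following holds for every cell $C$ and pattern $\mathcal P$. Every independent set of $H$ in $N_C$ whose boxes all belong to $\mathcal P$ has size at most $3tD/L$.*

*Proof.* Fix $\mathcal P$ and a cell $C$ of colour $j$. If step $i$ is regular and places a base vertex $a$ at $C$, let $Z_i$ be the independence number of the graph on that gadget's set $X_{a,\mathcal P}$ formed by its surviving edges. Otherwise put $Z_i=0$.

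At a regular step, condition on the gadget and on placing $a$ at $C$. An edge fails to survive only if the block is rejected, its ends are $j'$-close, or one of its diamonds has $j'$-close tips. By (∗), (G1) and (3), this has probability at most
$$2\beta\left(2\binom m2+1\right)\le\frac1m.$$
Lemma 8(a) now gives
$$\mathbb E[Z_i\mid\text{past}]\le\frac mM\cdot\frac DL.$$
Also $0\le Z_i\le mf$. Using $e^x\le1+2x$ on $[0,1]$ at each step,
$$\mathbb E\exp\!\left(\frac{\sum_iZ_i}{mf}\right)\le\exp\!\left(\frac{2tD}{Lmf}\right).$$
By Markov's inequality,
$$\Pr\!\left(\sum_iZ_i>\frac{3tD}L\right)\le\exp\!\left(-\frac{tD}{Lmf}\right)\le\exp(-M^{0.4}).$$
Take a union bound over the $2MA_0^r=M^{O(1)}$ choices of $C$ and $\mathcal P$. When Lemma 10(a) holds, every step is regular, and the independent sets in question have size at most $\sum_iZ_i$. ∎

### 4.3 Proof of Theorem 1

Fix an outcome satisfying Lemmas 10–12. Suppose that $H$ has an independent set $I$ of size $k$.

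By Lemma 10(b), some $I_1\subseteq I$ of size at least $k/10$ is transversal in one colour. If every ball were light for $I_1$, Lemma 10(d) would give at least $(1-\nu/2)|I_1|^2$ pairs that are close in neither colour. This would contradict Lemma 11. Hence some ball $U_C$, say of colour $j$, contains more than $\theta k/10$ vertices of $I$.

Split these vertices according to membership in $N_C$ and take the larger part. Retain one of its vertices in each $j'$-cell that it meets. By Lemma 10(c), we obtain a $j'$-transversal set $I_2\subseteq I\cap U_C$ with
$$|I_2|\ge\frac{\theta k}{20\ln^2N}\ge k_0,$$
and either $I_2\subseteq N_C$ or $I_2\cap N_C=\varnothing$.

By Lemma 10(c), the ball of every cell other than $C$ is light for $I_2$. Call a pair from $I_2$ *good* if it lies in none of these balls. By Lemma 10(d), all but $\nu|I_2|^2/2$ pairs are good. Good pairs are not $j'$-close.

Suppose that a good pair $\{y,z\}$ is $j$-blocked. It is not an edge of $H_j$, since then it would lie in the ball of every cell of its block. So there is a vertex $x$ as in the definition of blocking, and goodness forces $x\in C$. As $xz\in E(H_j)$, we have $z\in N_C$, and hence also $y\in N_C$.

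Thus, in the unique accepted block containing both $C$ and $y$, the bases of $x$ and $y$ are adjacent. By (G1), $x,y$ are not the tips of a diamond. So $x$ is adjacent to both $y$ and $z$, and its label lies in $F_C(y)\cap F_C(z)$.

We have shown that a good pair can be $j$-blocked only if it lies in $N_C$ and its boxes intersect. There are now two cases.

**Case 1: $I_2\cap N_C=\varnothing$, or $I_2\subseteq N_C$ and more than $\nu|I_2|^2$ pairs have disjoint boxes.** Then at least $\nu|I_2|^2/2$ pairs are neither $j'$-close nor $j$-blocked. Lemma 11, applied to colour $j'$, gives an edge in $I_2$, a contradiction.

**Case 2: $I_2\subseteq N_C$ and at most $\nu|I_2|^2$ pairs have disjoint boxes.** By Lemma 8(b), the boxes of at least
$$\frac{k_0}{2L^{1/4}}\ge\frac{N^{1/2}L^{-3/8}}{2\ln^3N}$$
vertices of $I_2$ belong to one pattern. This exceeds $3tD/L=O(N^{1/2}L^{-3/4})$, contradicting Lemma 12.

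Therefore $\alpha(H)<k$. Together with Lemma 9, this gives
$$R(K_4^*,K_k)>N\ge\tfrac14k^2L^{1/4}.$$
Both $k$ and $L$ are $e^{\Theta(r)}$, so the right side is at least $k^{2+2\varepsilon}$ for a constant $\varepsilon>0$. Increasing $r$ by $301$ multiplies $k$ by a bounded factor. Monotonicity of Ramsey numbers then gives $R(K_4^*,K_k)\ge k^{2+\varepsilon}$ for every large $k$. ∎

## 5. Concluding remarks

The exponent $\varepsilon$ produced here is extremely small, and we have not tried to optimise it. The growth exponent of $R(K_4^*,K_k)$ now lies between $2+\varepsilon$ and $5/2$. That of the optimal binding function for $(P_2\cup P_3)$-free graphs lies between $2+\varepsilon$ and $3$; we do not improve Chen's upper bound.

Together with [4], our result completes the classification for subdivisions of $K_4$: such a graph is Ramsey size-linear if and only if it has at least six vertices.
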